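\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{A Gibbs Stable Fano Manifold without K\"ahler-Einstein Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

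\begin{abstract}
We construct a Fano manifold with finite automorphism group which is Gibbs
stable in the sense of Berman and admits no K\"ahler-Einstein metric. This
disproves the conjectured equivalence between Gibbs stability and K-stability,
and shows that Gibbs stability is strictly weaker than its uniform version.
The proof combines a degeneration to a manifold with a $\CC^*$-action with a
local integrability criterion for Slater determinants.
\end{abstract}

\maketitle

\section*{Introduction}

Even when a Fano manifold is known to carry a K\"ahler-Einstein metric, one can
seldom write the metric down. Berman \cite{Ber18,Ber20} proposed to recover it
by sampling a large number of points according to a probability measure
defined in purely algebraic terms. This measure exists only if a certain
integral converges, a condition that he called \emph{Gibbs stability}. He
conjectured that it characterizes the Fano manifolds with a unique
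K\"ahler-Einstein metric, that is, the K-stable ones.

We recall the definition. Let $X$ be a Fano manifold and let $s_1,\ldots,s_N$,
with $N=N_k$, be a basis of $H^0(X,-kK_X)$. The \emph{Slater determinant}
$\det(s_i(x_j))$ is a section of $-kK_{X^N}$. Denote by $\cD_k$ its divisor
divided by $k$, and by $\gamma_k(X)$ the log canonical threshold of $\cD_k$.
The measure $|\det|^{-2/k}$ on $X^N$ has finite mass exactly when
$\gamma_k(X)>1$. The manifold is \emph{Gibbs stable} if $\gamma_k(X)>1$ for all
large $k$, and \emph{uniformly Gibbs stable} if $\liminf\gamma_k(X)>1$.

Fujita \cite{Fuj16} proved that uniform Gibbs stability implies K-stability.
Fujita and Odaka \cite{FO18} then obtained the inequality
$\gamma_k\leq\delta_k$, where the $\delta_k$ converge to the stability threshold
$\delta$ \cite{BJ20}. In particular a Gibbs stable manifold is K-semistable.
Andreasson, Berman and Svensson \cite[Conjecture 1.1]{ABS} extended Berman's
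conjecture to manifolds with vector fields, and proved it for log Fano curves.
When $\Aut(X)$ is finite, their conjecture says that Gibbs stability, uniform
Gibbs stability and K-stability are equivalent. They caution that the first
equivalence may be too optimistic. Testing it is difficult, since few
higher dimensional examples of Gibbs stability are known (see \cite{ABS}).

\begin{thma}
There exists a Fano manifold $X$ of dimension $27$, with finite automorphism
group, such that:
\begin{enumerate}
\item $X$ is Gibbs stable;
\item $X$ is K-semistable but not K-polystable, so it admits no
K\"ahler-Einstein metric;
\item $\gamma_k(X)\to1$, so $X$ is not uniformly Gibbs stable.
\end{enumerate}
\end{thma}

Thus the canonical point processes may exist at all large levels although there
is no K\"ahler-Einstein metric for them to approximate. The theorem does not
contradict the uniform version of the conjecture, for which we refer to
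\cite{XZ26}.

The manifold is the projectivization $X=\PP(\cE)$ of a non-split extension
\[
0\longrightarrow E_1\longrightarrow\cE\longrightarrow E_2\longrightarrow0
\]
of two bundles of rank $7$, over the product of a cubic sevenfold and a
sevenfold cut out by four quadrics. It degenerates to $X_0=\PP(E_1\oplus E_2)$,
on which $\CC^*$ acts with fixed components $Z_+=\PP(E_1)$ and $Z_-=\PP(E_2)$,
both of codimension $7$. Only $Z_+$ persists in $X$. Write $S_k(Z_+)$ for the
mean order of vanishing along $Z_+$ of the sections of $-kK$, divided by $k$.
It takes the same value on $X$ and on $X_0$.

\begin{thmb}
The manifold $X_0$ is K-polystable and $\CC^*$ is a maximal torus of
$\Aut(X_0)$. One has $S_k(Z_+)\to7$, and $S_k(Z_+)<7$ for all large $k$.
\end{thmb}

In other words, the degeneration has vanishing Futaki invariant, and its
quantized Futaki invariants \cite{ST19} have the stabilizing sign. Several
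earlier examples are close in spirit. Tian \cite{Tia97} obtained manifolds
without K\"ahler-Einstein metric by deforming a more symmetric one. Ono, Sano
and Yotsutani \cite{OSY12} showed that higher Futaki invariants need not vanish
on a K\"ahler-Einstein manifold. Keller and Ross \cite{KR14} used a Gieseker
stable extension to separate Chow stability from the existence of a metric of
constant scalar curvature on a ruled manifold.

Theorem B concerns a single valuation, whereas Gibbs stability involves all the
valuations of $X^N$. Since $\gamma_k(X)\to1$, an asymptotic estimate of
$\gamma_k$ cannot decide the question. We therefore locate the points where
$\cD_k$ could fail to be klt.

\begin{thmc}
For all large $k$:
\begin{itemize}
\item $(X^N,\cD_k)$ is klt at every configuration with at most $N/2$ points on
$Z_+$;
\item $(X_0^N,\cD_k)$ is klt at every configuration with at most $N/2$ points on
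each of $Z_+$ and $Z_-$.
\end{itemize}
\end{thmc}

A valuation of $X^N$ which sends a majority of the points to $Z_+$ is then
rescaled along the degeneration until its center is of the second type. The
rescaling changes its log discrepancy by exactly a positive multiple of
$7-S_k(Z_+)$, and Theorem A follows.

For Theorem C we factor the determinant by revealing the points one at a time,
and we bound the mean energy by the entropy, as is usual for mean field limits
\cite{MS82,Kie93,Ber18}. Demailly's approximation reduces the factors to a
finite dimensional family. The strict inequality comes from the order in which
the points are revealed: those lying on the critical subvariety are placed
slightly earlier than the others.

The example suggests the following replacement for the conjecture.

\begin{question}
Is a Fano manifold with $\delta_k>1$ for all large $k$ always Gibbs stable?
\end{question}

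The article is organized as follows. Section~\ref{sec_not} fixes notations and
lists the results that we quote. In Section~\ref{sec_local} we prove the
integrability criterion, for any K-semistable Fano manifold. The two manifolds
are constructed in Section~\ref{sec_ex}, where Theorem B is proved.
Section~\ref{sec_crit} checks the hypothesis of the criterion and proves
Theorem C. Theorem A is proved in Section~\ref{sec_main}.

\section{Notations}
\label{sec_not}

We work over $\CC$. For a vector bundle $E$, we denote by $\PP(E)$ the space of
lines in $E$ and by $\xi$ the class of $\OO(1)$.

Let $(Y,\Delta)$ be a log Fano pair, $L=-K_Y-\Delta$, $V=H^0(Y,kL)$ and
$N=\dim V$. A valuation $u$ has a log discrepancy $A(u)=A_{Y,\Delta}(u)$. It
filters $V$, with jumping numbers $\lambda_1\leq\cdots\leq\lambda_N$. We set
\[
S_k(u)=\frac1{kN}\sum_i\lambda_i,\qquad S(u)=\lim_kS_k(u),\qquad
\beta(u)=A(u)-S(u),
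\]
and $\delta_k=\inf A/S_k$, $\delta=\inf A/S$. For a nonzero subspace
$W\subset V$, we let $u(W)$ be the minimum of $u$ on $W$. Thus
$u(W)\leq\lambda_{\codim W+1}$.

We use the following facts on K-stability.
\begin{enumerate}
\item[(K1)] The pair is K-semistable if and only if $\beta\geq0$ on divisorial
valuations. The Futaki invariant of a nontrivial special test configuration is a
positive multiple of $\beta(u)$, where $u$ is the valuation induced by its
central fiber \cite{Fuj19,Li17}.
\item[(K2)] K-polystability can be tested on special test configurations that
are equivariant under a given torus \cite{LWX21}. On a K-polystable pair, a
divisorial valuation with $\beta=0$ is induced, up to scaling, by a one parameter
subgroup of $\Aut(Y,\Delta)$ \cite[Theorem 4.1]{BX19}.
\item[(K3)] A crepant finite Galois cover of a K-polystable pair is K-polystable
\cite{LZ22}.
\item[(K4)] If the pair is K-polystable and $T$ is a maximal torus of its
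automorphism group, there is $c>0$ such that every $T$-invariant valuation with
$A<\infty$ has a twist by a real cocharacter of $T$ which satisfies
$S\leq(1-c)A$ \cite{XZ20,LXZ22}.
\item[(K5)] For each $\eta>0$ and all large $k$, the inequality
$S_k(u)\leq(1+\eta)S(u)$ holds for every $u$ with $A(u)<\infty$
\cite[Corollary 3.6]{BJ20}.
\end{enumerate}

Now let $Y$ be a Fano manifold of dimension $n$, with $\Delta=0$. Fix a smooth
metric $|\cdot|$ on $L$ with positive curvature $\omega$, and a smooth volume
form $\nu$ of mass one. We equip $V$ with the norm
$\|s\|^2=e^k\int|s|^2d\nu$. For large $k$ we have
$\sup|s|^2\leq\|s\|^2\leq e^k\sup|s|^2$. To a nonzero subspace $W\subset V$ we
attach the $\omega$-plurisubharmonic function
\[
\varphi_W(x)=\frac1k\log\sup\{|s(x)|^2\ ;\ s\in W,\ \|s\|=1\}.
\]
It increases with $W$, and $-1\leq\sup\varphi_W\leq0$.

For a nonnegative combination $\psi=\sum a_i\varphi_{W_i}$ we write
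$u(\psi)=\sum a_iu(W_i)/k$. Let $c_x(\psi)$ be the supremum of the $\gamma$ such
that $e^{-\gamma\psi}$ is integrable near $x$. It is the infimum of
$A(u)/u(\psi)$ over the divisorial valuations whose center contains $x$. We use
the following analytic facts.
\begin{enumerate}
\item[(A1)] There are $\alpha,C>0$ such that $\int e^{-\alpha\varphi}d\nu\leq C$
for all $\omega$-plurisubharmonic $\varphi$ with $\sup\varphi\geq-2$
\cite{Tia87}.
\item[(A2)] Log canonical thresholds are lower semicontinuous in smooth
families. If $\psi_j\to\psi$ in $L^1$ and $c_x(\psi)>\gamma$ on a compact set
$K$, then $\int_Ke^{-\gamma\psi_j}d\nu$ is bounded for large $j$ \cite{DK01}.
\item[(A3)] On a smooth variety, $u(f)\leq A(u)\operatorname{mult}_x(f)$ for
every point $x$ of the center of $u$ (Skoda, see \cite{DK01}).
\end{enumerate}

Finally, $\Ent$ denotes the relative entropy of a probability measure on a power
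of $Y$ with respect to the corresponding power of $\nu$. It satisfies
\begin{equation}
\label{eq_dual}
\int f\,d\mu\leq\Ent(\mu)+\log\int e^fd\nu^{\otimes p}
\qquad\text{for $\mu$ on $Y^p$.}
\end{equation}
The entropies of the marginals on disjoint sets of coordinates add up to at most
$\Ent(\mu)$. If $\mu$ is symmetric, its marginal on $q$ coordinates has entropy
at most $\frac qp\Ent(\mu)$ (Han's inequality \cite{Han78}).

The symbol $C_k$ stands for a finite constant that may depend on $k$ and on all
the parameters fixed so far. Its size will never matter.

\section{Local integrability of Slater determinants}
\label{sec_local}

In this section $Y$ is a K-semistable Fano manifold.

\subsection{Statement of the criterion}

\begin{defn}
Let $P\geq2$ be an integer. A \emph{$P$-chain} is a sequence of subspaces
$W_1\supset\cdots\supset W_{P-1}$ of $V$ such that
$bN/P-3<\codim W_b\leq bN/P$. Its \emph{potential} is
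\[
\Psi=\frac1P\sum_{b=1}^{P-1}\varphi_{W_b}.
\]
\end{defn}

\begin{lem}
\label{lem_chain}
Fix $P$ and $\eta>0$. For large $k$, every $P$-chain and every divisorial
valuation satisfy $u(\Psi)\leq(1+\eta)S(u)$. In particular
$c_x(\Psi)\geq1/(1+\eta)$ for all $x$.
\end{lem}

\begin{proof}
Put $W_P=0$. We have $u(W_b)\leq\lambda_i$ whenever
$\codim W_b<i\leq\codim W_{b+1}$, and there are at least $N/P-3$ such indices.
Hence $u(\Psi)\leq\frac N{N-3P}S_k(u)$. Apply (K5) and (K1).
\end{proof}

\begin{prop}
\label{prop_local}
Let $C_+$ and $C_-$ be disjoint closed subsets of $Y$, possibly empty. Assume
the following.
\begin{itemize}
\item[$(*)$] For every rational $t_0\in(0,1/4)$ there is $\varepsilon>0$ with
this property. Let $P$ be large with $t_0P\in\mathbb Z$, and let $k$ be large
depending on $P$. Then for each subspace $W\subset V$ there is a sign $\sigma$
such that $c_x(\Psi)>1+\varepsilon$ for all $x\notin C_\sigma$ and all
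$P$-chains with $W_{t_0P}=W$.
\end{itemize}
Then, for all large $k$, the pair $(Y^N,\cD_k)$ is klt at every configuration
with at most $N/2$ points on each of $C_+$ and $C_-$.
\end{prop}

\subsection{Approximation at a fixed level}

We use Demailly's approximation \cite{Dem92}. Fix a sufficiently positive
hermitian line bundle $M$. Let $m\geq1$, and let $\varphi\leq0$ be
$\omega$-plurisubharmonic. Set
\[
\varphi^\sharp=\frac1m\log\sum_j|\sigma_j|^2,
\]
where $(\sigma_j)$ is an orthonormal basis of the space of sections of $mL+M$
with $\int|\sigma|^2e^{-m\varphi}d\nu<\infty$. The extremal characterization of
Bergman kernels shows that $\varphi^\sharp$ increases with $\varphi$. The
Ohsawa--Takegoshi theorem and the definition give, respectively,
\begin{equation}
\label{eq_dem}
\varphi^\sharp\geq\varphi-C,\qquad
\int e^{m(\varphi^\sharp-\varphi)}d\nu\leq h^0(mL+M).
\end{equation}
Since $\varphi\leq0$, we have $\int|\sigma_j|^2d\nu\leq1$. So the functions
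$e^{m\varphi^\sharp}$ lie in a bounded subset of a finite dimensional space of
smooth functions, and this subset depends only on $m$.

Fix $m_0\geq2$ such that $kL$ generates jets of order $\lfloor k/m_0\rfloor$ at
every point when $k$ is large. For almost every $(x_1,\ldots,x_N)\in Y^N$, the
sections vanishing at all the points except $x_i$ form a line $\ell_i$. Define
the \emph{depth} of the configuration by
\[
R=\max\Bigl(0,\ \max_i\sup_Y\bigl(-\varphi_{\ell_i}^\sharp\bigr)\Bigr).
\]
If $W$ is the space of sections vanishing on a proper subset of the
configuration, then $W$ contains some $\ell_i$. Therefore
$\varphi_W^\sharp\geq-R$.

\begin{lem}
\label{lem_depth}
Let $m\geq m_0$. There is a constant $C_m$ such that, for large $k$, every
probability measure $\mu$ on $Y^N$ of finite entropy satisfies
\[
\int R\,d\mu\leq\frac{C_m}N\Ent(\mu)+C_k.
\]
\end{lem}

\begin{proof}
By \eqref{eq_dual}, it is enough to prove that
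$\nu^{\otimes N}(R>a)\leq C_ke^{-c_mNa}$ for large $a$, with $c_m>0$ independent
of $k$. At the cost of a factor $N$ we consider only $\ell_N$. Let $s$ be a unit
vector of $\ell_N$.

Assume that $\varphi_{\ell_N}^\sharp<-a$ somewhere. The functions
$e^{m\varphi^\sharp}$ are uniformly Lipschitz, so
$\varphi_{\ell_N}^\sharp\leq-a+C_m$ on a ball of radius $2e^{-ma}$. By
\eqref{eq_dem}, we get $|s|^2\leq C_ke^{-ka}$ on a ball of radius $e^{-ma}$,
whose center $y$ can be taken in a fixed net of cardinality $O(e^{2nma})$. By the
Cauchy estimates, the Taylor coefficients of $s$ at $y$ of order at most $k/4m$
have squared modulus at most $C_ke^{-ka/2}$.

Let $V_y\subset V$ be the subspace where these coefficients vanish. The jet map
is onto at every point of the compact manifold $Y$. Hence
$\dim V_y\leq(1-c')N$ for some $c'>0$ depending only on $m$, and $s$ lies at
squared distance at most $C_ke^{-ka/2}$ from $V_y$. Put $\epsilon=e^{-ka/4}$. For
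large $a$ we obtain
\begin{equation}
\label{eq_event}
\text{a unit vector $s'\in V_y$ with }\sum_{j<N}|s'(x_j)|^2\leq\epsilon.
\end{equation}

We bound the probability of \eqref{eq_event} for a fixed $y$, by the determinant
ratio argument familiar from linear regression \cite{LW82}. For $0\leq l<N$
define a hermitian form on $V_y$ and a function on $Y$ by
\[
q_l(f)=\epsilon\|f\|^2+\sum_{j\leq l}|f(x_j)|^2,\qquad
\psi_l(x)=\frac1k\log\sup_{0\neq f\in V_y}\frac{\epsilon|f(x)|^2}{q_l(f)}.
\]
The function $\psi_l$ is $\omega$-plurisubharmonic and depends only on
$x_1,\ldots,x_l$. We have
\[
\frac{\det q_{l+1}}{\det q_l}=1+\epsilon^{-1}e^{k\psi_l(x_{l+1})},\qquad
\frac{\det q_{N-1}}{\det q_0}\leq(N/\epsilon)^{(1-c')N}.
\]
Taking the product over $l$ gives
\[
-\sum_{l=0}^{N-2}\psi_l(x_{l+1})\geq(c'N-1)\frac a4-C_k.
\]
When \eqref{eq_event} holds, $q_l(s')\leq2\epsilon$, so $\sup\psi_l\geq-2$ for
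all $l$. We may thus replace $\psi_l$ by $0$ whenever $\sup\psi_l<-2$. Apply (A1)
to the variables $x_{N-1},\ldots,x_1$ in turn, and then Markov's inequality. The
probability of \eqref{eq_event} is at most $C_ke^{-\alpha(c'N-1)a/4}$. For large
$k$ this absorbs the cardinality of the net.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_local}}

The parameters are chosen in the order $t_0$, $\varepsilon$, $s$, $\gamma$, $m$,
$P$, $k$. None of these choices depends on the configuration.

\subsubsection{Groups and weights}

The sections of multiplicity greater than $k/m_0$ at a given point have
codimension at least a fixed fraction of $N$. By (A3) we can therefore fix a
rational $t_0\in(0,1/4)$ such that, for large $k$,
\begin{equation}
\label{eq_early}
c_x(\varphi_W)\geq2\quad\text{for all $x$, whenever }\codim W\leq2t_0N.
\end{equation}
Let $\varepsilon$ be given by $(*)$, and fix
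$0<s<\min(t_0,\varepsilon)/2$.

Take a configuration as in the statement. Divide the indices into three groups
$g\in\{+,-,0\}$, according to whether the point lies on $C_+$, on $C_-$ or on
neither. Let $n_g=\theta_gN$ be the sizes of the groups, so that
$\theta_\pm\leq1/2$. Choose a compact neighborhood $K_g$ of the points of the
group $g$, disjoint from $C_\sigma$ for each sign $\sigma\neq g$. Set
$K=\prod_gK_g^{n_g}$.

Let $h$ be the function equal to $0$ on $[0,t_0]$, to $1/t_0$ on $(t_0,2t_0]$ and
to $-1/(1-2t_0)$ on $(2t_0,1]$. Given a sign $\sigma$, define probability
densities on $[0,1]$ by
\[
p_\sigma=1+sh,\qquad
p_g=1-\frac{\theta_\sigma}{1-\theta_\sigma}\,sh\quad(g\neq\sigma).
\]
They are at least $1/2$, and $\sum_g\theta_gp_g=1$. For a $P$-chain put
\[
\Psi_g=\frac1P\sum_{b=1}^{P-1}p_g(b/P)\,\varphi_{W_b}.
\]
Define $\Psi_g^\sharp$ by the same formula, with $\varphi_{W_b}^\sharp$ in place
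of $\varphi_{W_b}$. With $s'=s/(1-2t_0)$ we have
\[
\Psi_\sigma\geq(1-s')\Psi+s'\varphi_{W_{2t_0P}},\qquad
\Psi_g\geq(1+2s)\Psi\quad(g\neq\sigma).
\]
By \eqref{eq_early} and Lemma~\ref{lem_chain} with $\eta=s'/4$, we get
$1/c_x(\Psi_\sigma)\leq1-s'/4$ everywhere. If $\sigma$ is the sign that $(*)$
attaches to $W_{t_0P}$, we also have
$c_x(\Psi_g)\geq(1+\varepsilon)/(1+2s)$ on $K_g$ for $g\neq\sigma$. So there is
$\gamma>1$, independent of $P$ and $k$, such that $c_x(\Psi_g)>\gamma$ on $K_g$
for every $g$.

The chains with a given $W_{t_0P}$ form a compact set. By (A2), the integrals of
$e^{-\gamma\Psi_g}$ over $K_g$, taken with the same sign, stay bounded when
$W_{t_0P}$ varies in a small neighborhood. Cover the relevant Grassmannians by
finitely many such neighborhoods. We obtain a Borel choice of sign
$\sigma=\sigma(W_{t_0P})$ for which, using \eqref{eq_dem},
\begin{equation}
\label{eq_unif}
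\int_{K_g}e^{-\gamma\Psi_g^\sharp}d\nu\leq C_k
\quad\text{for all $g$ and all $P$-chains.}
\end{equation}

\subsubsection{The ordering}

Let $(x_1,\ldots,x_N)\in K$ have nonzero determinant. Give the $l$-th index of
the group $g$ the \emph{time} $t$ defined by $\int_0^tp_g=l/n_g$. Order all the
indices by time, breaking ties by a fixed rule. Exactly
$\lfloor n_g\int_0^tp_g\rfloor$ indices of the group $g$ have time at most $t$.
Consequently the spaces $W_b$ of sections vanishing at the points of time at most
$b/P$ form a $P$-chain. The times up to $t_0$ do not involve $\sigma$. They
determine $W_{t_0P}$, and we use $\sigma=\sigma(W_{t_0P})$ for the later ones.

For an index $i$, let $\varphi_i$ be the function attached to the space of
sections vanishing at the points that precede $i$. Compute the determinant in an
orthonormal basis. The Gram--Schmidt process, applied to the evaluation
functionals, gives
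\[
H:=-\frac1k\log|\det|^2=-\sum_i\varphi_i(x_i).
\]

Let $\mu$ be a probability measure on $K$ with bounded density, invariant under
permutations inside each group. Write $\EE$ for its expectation and
$D=\Ent(\mu)$. We claim that, for suitable $m$ and $P$ and all large $k$,
\begin{equation}
\label{eq_claim}
\EE H\leq D/\gamma'+C_k
\end{equation}
with $\gamma'>1$ and $C_k$ independent of $\mu$.

The proposition follows from this claim. Take $\mu$ proportional to
$e^{\gamma'\min(H,a)}\nu^{\otimes N}$ on $K$. The logarithm of the normalizing
constant equals $\gamma'\EE\min(H,a)-D$, which is bounded above independently of
$a$. Hence $e^{\gamma'H}$ is integrable on $K$.

\subsubsection{Proof of the claim}

Integrate the variables in the reverse of their order and use \eqref{eq_dem}.
This bounds the integral of $\exp\bigl(m\sum_i(\varphi_i^\sharp-\varphi_i)(x_i)\bigr)$
by $C_k$. By \eqref{eq_dual},
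\begin{equation}
\label{eq_one}
\EE H\leq\frac Dm+C_k-\sum_i\EE\varphi_i^\sharp(x_i).
\end{equation}

Call a group \emph{large} if $n_g\geq N/P$. At most $3N/P+3$ indices have time
greater than $1-1/P$ or belong to a group that is not large. For these we use
$-\varphi_i^\sharp\leq R$.

For a large group $g$, let $I_g$ be the set of its last
$\lfloor n_g/2P\rfloor$ indices. Since $p_g\geq1/2$, their times exceed $1-1/P$
for either sign. Let $j\in I_g$, and let $i$ be an index of $g$ of time at most
$1-1/P$. Exchanging $x_i$ and $x_j$ preserves $\mu$. It also preserves
$\varphi_i$ and the condition on the time of $i$. Indeed, if that time is at most
$t_0$ these do not involve $\sigma$, and otherwise $\sigma$ depends on neither
$x_i$ nor $x_j$. We may therefore replace $\varphi_i^\sharp(x_i)$ by
$\varphi_i^\sharp(x_j)$ inside the expectation.

If the time of $i$ lies in $((b-1)/P,b/P]$, then
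$\varphi_i^\sharp\geq\varphi_{W_b}^\sharp$. The number of such $i$ in the group
$g$ differs from $n_gp_g(b/P)/P$ by less than one. Averaging over $j\in I_g$, we
find
\begin{equation}
\label{eq_two}
-\sum_i\EE\varphi_i^\sharp(x_i)\leq
\sum_{g\text{ large}}\frac{n_g}{|I_g|}\,\EE\sum_{j\in I_g}\bigl(-\Psi_g^\sharp(x_j)\bigr)
+\Bigl(\frac{3N}P+3+3P\Bigr)\EE R+C_k.
\end{equation}

The function $\Psi_g^\sharp$ is random, but it has few possible values. Let
$a\geq1$ be an integer, and consider the tuples
$(\sigma,e^{m\varphi_{W_1}^\sharp},\ldots,e^{m\varphi_{W_{P-1}}^\sharp})$ that
occur when $a-1\leq R<a$. The functions in these tuples are at least $e^{-ma}$,
and they lie in a fixed bounded subset of a finite dimensional space. So there is
a subset $\mathcal N_a$ of at most $e^{C_{m,P}a}$ of these tuples, such that every
tuple has the same sign as a member of $\mathcal N_a$ and agrees with it up to
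factors between $1/2$ and $2$. Define a function on $K_g^{I_g}$ by
\[
\Phi=\sup_{a\geq1}\ \max_{\mathcal N_a}\Bigl(-\gamma\sum_{j\in I_g}\Psi_g^\sharp(x_j)
-(C_{m,P}+1)a\Bigr).
\]
By \eqref{eq_unif}, $\int e^\Phi\leq C_k\sum_ae^{-a}$. Let $\mu_{I_g}$ be the
marginal of $\mu$ on the coordinates in $I_g$. Then \eqref{eq_dual} yields
\[
\gamma\,\EE\sum_{j\in I_g}\bigl(-\Psi_g^\sharp(x_j)\bigr)
\leq\Ent(\mu_{I_g})+(C_{m,P}+1)\EE R+C_k.
\]
We have $n_g/|I_g|\leq4P$ for large $k$. Han's inequality and superadditivity
give $\sum_g\frac{n_g}{|I_g|}\Ent(\mu_{I_g})\leq D$. Together with
\eqref{eq_one}, \eqref{eq_two} and Lemma~\ref{lem_depth}, this shows that
\[
\EE H\leq\Bigl(\frac1\gamma+\frac1m+\frac{3C_m}P+\frac{C'_{m,P}}N\Bigr)D+C_k.
\]
The coefficient of $D$ is less than one if we take $m$, then $P$, then $k$ large.
This proves \eqref{eq_claim}. \qed

\section{Two projective bundles}
\label{sec_ex}

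\subsection{Construction}

Put $r=7$. Let $B_1\subset\PP^8$ be the Fermat cubic. Let $B_2\subset\PP^{11}$ be
the intersection of four general diagonal quadrics. Both are smooth of dimension
$r$ and carry no nonzero vector field.

Raising the coordinates to the third, respectively second, power defines Galois
covers $f_i:B_i\to\PP^r$. The first is branched with index $3$ along $9$
hyperplanes in general position. The second is branched with index $2$ along $12$
such hyperplanes. In both cases $K_{B_i}=f_i^*(K_{\PP^r}+\Delta_i)$, where the
branch divisor $\Delta_i$ has degree $6$. Setting $L_i=f_i^*\OO(1)$, we get
$-K_{B_i}=2L_i$.

Define bundles of rank $r$ by
\[
E_i=\ker\bigl(\OO_{B_i}^{\,r+1}\longrightarrow L_i\bigr)=f_i^*\bigl(\Omega_{\PP^r}(1)\bigr),
\]
and use the same letters for their pullbacks to $B=B_1\times B_2$. The space
$H^1(B_1,E_1)=H^0(L_1)/\CC^{r+1}$ is nonzero, and so is $H^0(B_2,E_2^*)$. Choose
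a nonzero class
\[
e\in H^1(B_1,E_1)\otimes H^0(B_2,E_2^*)\subset\operatorname{Ext}^1_B(E_2,E_1),
\]
and let $\cE$ be the corresponding extension. Set
\[
X=\PP(\cE),\qquad X_0=\PP(E_1\oplus E_2).
\]
These manifolds have dimension $4r-1=27$ and anticanonical class
$2r\xi+L_1+L_2$. The bundles $E_i^*$ are globally generated, so $\xi$ is nef on
both, and both are Fano. The anticanonical class is primitive, because $L_1$ and
$L_2$ are three and two times the hyperplane classes. Hence the fractional levels
$k$ allowed in \cite{ABS} do not occur.

The torus $T=\CC^*$ acts on $X_0$, with fixed components $Z_+=\PP(E_1)$ and
$Z_-=\PP(E_2)$. Let $v_\pm=\ord_{Z_\pm}$, so that $A(v_\pm)=r$. We also regard
$Z_+$ as a submanifold of $X$, and $v_+$ as a valuation on $X$.

\subsection{The Futaki invariant and its quantization}

Let $F_i\subset B_i\times\PP^r$ be the projectivization of $E_i$ over $B_i$. It
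is a divisor of class $L_i+\xi$. Let $Q=F_1\times F_2$. The weight decomposition
of $H^0(X_0,-kK_{X_0})$ is $\bigoplus_{j=0}^{2rk}V_j$, where
\[
V_j=H^0\bigl(F_1,(2rk-j)\xi+kL_1\bigr)\otimes H^0\bigl(F_2,j\xi+kL_2\bigr).
\]
On $V_j$ we have $v_+=j$ and $v_-=2rk-j$.

\begin{prop}
\label{prop_fut}
As $k\to\infty$, the distribution of $j/k$ converges to a probability measure on
$[0,2r]$ which is symmetric about $r$ and has a positive density on $(0,2r)$. In
particular $S(v_\pm)=r$. Moreover $S_k(v_+)<r$ for all large $k$.
\end{prop}

\begin{proof}
Let $\chi_i(k)=h^0(B_i,kL_i)$. The restriction sequence of $F_i$ gives
\begin{align*}
h^0(F_i,a\xi+kL_i)&=\binom{a+r}r\chi_i(k)-\binom{a+r-1}r\chi_i(k-1)\\
&=\chi_i(k)\binom{a+r-1}{r-1}(1+\epsilon_ia),
\end{align*}
where $\epsilon_i=\frac1r\bigl(1-\chi_i(k-1)/\chi_i(k)\bigr)$. Put $j=rk+y$. Then
$\dim V_j$ is the product of a positive even function of $y$ and of
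\[
\bigl(1+\epsilon_1(rk-y)\bigr)\bigl(1+\epsilon_2(rk+y)\bigr).
\]
Since $k\epsilon_i\to1$, the limit density of $y/k$ is proportional to
$(r^2-t^2)^{r-1}((r+1)^2-t^2)$. This proves the first assertion.

The odd part of the displayed product is $(\epsilon_2-\epsilon_1)y$. So
$S_k(v_+)-r$ has the sign of $\epsilon_2-\epsilon_1$, which is negative exactly
when $\chi_1/\chi_2$ is larger at $k$ than at $k-1$. The Hilbert series of $B_1$
and $B_2$ are $(1+t+t^2)/(1-t)^8$ and $(1+t)^4/(1-t)^8$. Up to positive constant
factors, they give
\begin{align*}
\chi_1&=z(z^2-1)(z^2-4)(z^2+5)=z^7+O(z^3), & z&=3(k+1),\\
\chi_2&=z^7+7z^5+O(z^3), & z&=2(k+1).
\end{align*}
The rational function $\chi_1/\chi_2$ is thus a positive multiple of
$1-\frac74(k+1)^{-2}+O(k^{-4})$. It is increasing for large $k$.
\end{proof}

\subsection{K-polystability of the split bundle}

The manifold $X_0$ is a crepant Galois cover of $(X',\Delta)$, where
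\[
X'=\PP\bigl(p_1^*\Omega(1)\oplus p_2^*\Omega(1)\bigr)\longrightarrow\PP^r\times\PP^r
\]
and $\Delta$ is the pullback of $\Delta_1+\Delta_2$. Let $I$ be a choice of $r+1$
branch hyperplanes in each factor. Let $\Delta_I$ be $\frac{r-1}{r+1}$ times the
sum of their pullbacks. Then $\Delta$ is the average of the $\Delta_I$, and all
these divisors have the same class. We argue by interpolation, as Fujita does for
hyperplane arrangements \cite{Fuj21}.

\begin{lem}
\label{lem_arr}
Each pair $(X',\Delta_I)$ is K-polystable.
\end{lem}

\begin{proof}
Use the chosen hyperplanes as coordinates $b_i$ and $b_i'$ on the two factors.
Let $x_i$ and $x_i'$ be the fiber coordinates, subject to
$\sum b_ix_i=\sum b_i'x_i'=0$. A torus $\mathbb T$ of rank $2r+1$ acts diagonally
on the pair. Its rational quotient is $\Pi=\PP^{r-1}\times\PP^{r-1}$, with
coordinates $z_i=b_ix_i$ and $z_i'=b_i'x_i'$. The divisors $z_i=0$ and $z_i'=0$
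form a simple normal crossing divisor $\Theta$ on $\Pi$.

Let $u$ be a $\mathbb T$-invariant divisorial valuation and let $\bar u$ be its
restriction to $\Pi$. Put $\zeta=\min_iu(z_i)+\min_iu(z_i')$. We have
$db_i\wedge dx_i=d\log b_i\wedge dz_i$. So a form of bidegree $(r,r)$ in $(z,z')$
defines rational volume forms on $X'$ and on $\Pi$ which differ by the invariant
volume form of $\mathbb T$. As $u$ is a Gauss extension of $\bar u$, these forms
have the same log discrepancy. This reads
\[
A_{X'}(u)=A_\Pi(\bar u)+r\zeta.
\]

The sections of $-k(K_{X'}+\Delta_I)$ have degree $k$ in $b$, degree $k$ in $b'$,
and total degree $2rk$ in $(x,x')$. Each weight space consists of the products of
one monomial, divisible by no $z_i$ or $z_i'$, with all the forms on $\Pi$ of some
bidegree $(e_1,e_2)$. Average over a basis of weight vectors and divide by $k$.
By symmetry, all the $x_i,x_i'$ have the same mean exponent $a$ in the monomials,
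all the $b_i,b_i'$ have the same mean exponent $a'$, and $e_1,e_2$ have the same
mean $\bar e$. Counting degrees, we find
\[
(r+1)a+\bar e=r,\qquad(r+1)a'+\bar e=1.
\]
Hence $\bar e\leq1$ and $a'+\frac{r-1}{r+1}=a$.

In each space of forms, choose a basis adapted both to $\bar u$ and to a monomial
order in some system of homogeneous coordinates on $\Pi$. Let $\Gamma$ be the
average of the divisors of all these forms, divided by $k$. Passing to initial
terms degenerates $\Gamma$ to $\bar e/r$ times a toric boundary. By
semicontinuity, $\bar u(\Gamma)\leq(\bar e/r)A_\Pi(\bar u)$. Also
$u(\Delta_I)+S_k(u)=r\zeta+a\,\bar u(\Theta)+\bar u(\Gamma)$, and
$\bar u(\Theta)\leq A_\Pi(\bar u)$. Therefore
\[
A_{X'}(u)-u(\Delta_I)-S_k(u)\geq\Bigl(1-a-\frac{\bar e}r\Bigr)A_\Pi(\bar u)
\geq\frac{r-1}{r(r+1)}A_\Pi(\bar u).
\]
So $\beta(u)\geq0$. Equality forces $\bar u$ to be trivial, and then $u$ comes
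from a one parameter subgroup of $\mathbb T$. We conclude by (K1) and (K2).
\end{proof}

\begin{proof}[Proof of Theorem B]
The assertions on $S_k$ are in Proposition~\ref{prop_fut}.

The invariant $\beta$ of $(X',\Delta)$ is the average of those of the
$(X',\Delta_I)$, so it is nonnegative. Suppose that it vanishes at a divisorial
valuation $u$. By Lemma~\ref{lem_arr} and (K2), for every $I$ the valuation $u$
is induced by a one parameter subgroup of $\Aut(X',\Delta_I)$. Such a subgroup
acts on each factor $\PP^r$, diagonally in the coordinates given by $I$. If this
action is nontrivial for one $I$, the center of $u$ on $\PP^r$ is a proper linear
subspace. It must then be an intersection of hyperplanes of $I$ for every $I$.
This contradicts general position, since $I$ may omit a branch hyperplane
containing the center. So the subgroup acts trivially on the base. The two
summands of the bundle are simple and admit no nonzero morphism between them, so
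the subgroup lies in $T$. Hence $(X',\Delta)$ is K-polystable, and so is $X_0$ by
(K3).

A torus of $\Aut(X_0)$ containing $T$ acts on the quotient $Q$ of the
$T$-bundle $X_0\setminus(Z_+\cup Z_-)$. By Blanchard's lemma it acts compatibly
on each $F_i$, on $B_i$ and on the second factor of $B_i\times\PP^r$. It acts
trivially on $B_i$. It therefore preserves every hyperplane of $\PP^r$, and acts
trivially on $Q$. So it equals $T$.
\end{proof}

\subsection{Invariant valuations}

The blow up of $X_0$ along $Z_+\cup Z_-$ is a $\PP^1$-bundle over $Q$. A
$T$-invariant valuation $u$ of $X_0$ is thus given by its restriction $u'$ to
$Q$, a sign, and the value $\rho\geq0$ that it takes on the ideal of $Z_\pm$. We
have
\[
A(u)=r\rho+A(u'),\qquad u(f)=\rho\,v_\pm(f)+u'(f)\quad\text{for }f\in V_j.
\]
By Proposition~\ref{prop_fut}, $S(u)-r\rho$ depends only on $u'$, and so does
$\beta(u)$. Twisting changes only $\rho$ and the sign. So (K4) gives
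$\beta(u)\geq cA(u')$, which we record as follows.

\begin{cor}
\label{cor_gap}
There is $c\in(0,1)$ such that $S(u)\leq r\rho+(1-c)A(u')$ for every
$T$-invariant divisorial valuation $u$ of $X_0$.
\end{cor}

\section{Singularities of chain potentials}
\label{sec_crit}

\subsection{The degeneration}
\label{sec_deg}

Let $Y$ be either $X$ or $X_0$. Multiplying its extension class, $e$ or $0$, by
$t\in\CC$ gives a smooth test configuration $\cX\to\CC$ for $Y$, with central
fiber $X_0$. In a local splitting write the points of $Y$ as $[a:b]$, with
$a\in E_1$ and $b\in E_2$. The isomorphism from $Y$ to the fiber over $t\neq0$ is
$[a:b]\mapsto[ta:b]$. Let
\[
\pi:Y\setminus Z_+\longrightarrow Z_-,\qquad[a:b]\longmapsto[b].
\]
This is a torsor under the vector bundle $E_1\otimes\OO(1)$. As $t\to0$, a point
$x$ tends to $\bar x=x$ if $x\in Z_+$, and to $\bar x=\pi(x)\in Z_-$ otherwise.

A section $f$ of $-kK_Y$ defines a rational section of $-kK_{\cX/\CC}$. Its order
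along the central fiber is $v_+(f)-kr$, because the $r$ coordinates normal to
$Z_+$ are divided by $t$. A subspace $W$ tends to the $T$-invariant subspace
$\gr W$ spanned by its leading terms, and $v_+(\gr W)=v_+(W)$. In particular
$S_k(v_+)$ is the same on $X$ and on $X_0$.

If $\bar\Psi$ is the potential of the limit of a chain with potential $\Psi$,
then (A2) gives
\begin{equation}
\label{eq_semi}
c_x(\Psi)\geq c_{\bar x}(\bar\Psi).
\end{equation}
By equivariant resolution, the right hand side is computed by $T$-invariant
divisorial valuations. Note also that $X$ is K-semistable, since K-semistability
is an open condition \cite{BLX22}.

\subsection{Invariant chains}

Let $\lambda:[0,1]\to[0,2r]$ be the quantile function of the limit measure in
Proposition~\ref{prop_fut}. It is continuous and strictly increasing. Fix a
rational $t_0\in(0,1/4)$ and put $\lambda_0=\lambda(2t_0/3)$. In the rest of this
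section $P$ is large with $t_0P\in\mathbb Z$, and $k$ is large depending on $P$.
The constants $\varepsilon_1,\varepsilon_2,\varepsilon$ depend only on $t_0$.

\begin{lem}
\label{lem_inv}
There is $\varepsilon_1\in(0,1)$ with the following property. If a $P$-chain of
$T$-invariant subspaces on $X_0$ satisfies $v_+(W_{t_0P})<k\lambda_0$, then
$c_x(\Psi)>1+\varepsilon_1$ for all $x\in Z_+$. The same holds with $v_-$ and
$Z_-$.
\end{lem}

\begin{proof}
We have $v_+(W_b)/k\leq\lambda(b/P)+o(1)$ for every $b$, and
$v_+(W_b)/k<\lambda_0$ for $b\leq t_0P$. Since $\int_0^1\lambda=r$, we get
$v_+(\Psi)\leq r-\kappa$, where
$\kappa=\frac12\int_{2t_0/3}^{t_0}(\lambda-\lambda_0)>0$.

Let $u$ be an invariant divisorial valuation whose center meets $Z_+$. We may
take its sign to be $+$. By (A3) there is $C\geq1$ such that
$u'(f)\leq CkA(u')$ for all $j$ and all nonzero $f\in V_j$. Evaluating $u$ on a
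vector of lowest weight in each $W_b$, we obtain
\[
u(\Psi)\leq(r-\kappa)\rho+CA(u').
\]
Lemma~\ref{lem_chain} and Corollary~\ref{cor_gap} give a second bound:
\[
u(\Psi)\leq(1+\eta)\bigl(r\rho+(1-c)A(u')\bigr).
\]
Average the two bounds with weights $c/2C$ and $1-c/2C$. For small $\eta$, the
resulting coefficient of $\rho$ is less than $r$, and that of $A(u')$ is less than
$1$. This proves the first assertion. The second has the same proof, because the
limit measure is symmetric.
\end{proof}

\begin{cor}
\label{cor_dich}
Consider a $P$-chain on $Y$, and let $W=W_{t_0P}$.
\begin{enumerate}
\item If $v_+(W)<k\lambda_0$, then $c_x(\Psi)>1+\varepsilon_1$ for $x\in Z_+$.
\item If $v_+(W)\geq k\lambda_0$, then $c_x(\Psi)>1+\varepsilon_1$ for
$x\notin Z_+$.
\end{enumerate}
When $Y=X_0$, the same statements hold with $v_-$ and $Z_-$.
\end{cor}

\begin{proof}
The first statement follows from \eqref{eq_semi} and Lemma~\ref{lem_inv}. For the
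second, observe that the $V_j$ with $k\lambda_0\leq j\leq2rk-k\lambda_0$ have
total dimension $(1-4t_0/3+o(1))N$, which is less than $\dim W$. Hence
$v_-(\gr W)<k\lambda_0$. Now apply \eqref{eq_semi} and Lemma~\ref{lem_inv} at
$\bar x\in Z_-$. On $X_0$ we may also degenerate in the opposite direction.
\end{proof}

\subsection{Use of the extension class}

\begin{lem}
\label{lem_free}
There is $\varepsilon\in(0,\varepsilon_1)$ with the following property. Suppose
that the potential of a $P$-chain satisfies $c_x(\Psi)>1+\varepsilon_1$ on $Z_+$
if $Y=X$, or on $Z_+\cup Z_-$ if $Y=X_0$. Then $c_x(\Psi)>1+\varepsilon$ on all of
$Y$.
\end{lem}

\begin{proof}
Let $J$ be the multiplier ideal of $(1+\varepsilon_1)\Psi$ and let $\Sigma$ be its
zero set. The set $\Sigma$ is projective and disjoint from $Z_+$, and $\pi$ is an
affine morphism. So $\pi|_\Sigma$ is finite.

We claim that $\pi(\Sigma)\neq Z_-$. Suppose that a component $\Sigma'$ maps onto
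$Z_-$. If $Y=X$, the barycenters of the general fibers of $\Sigma'$ define a
rational section of $\pi$. It is regular, because $\pi|_{\Sigma'}$ is finite and
$Z_-$ is normal. This section lifts the inclusion $\OO(-1)\subset E_2$ to $\cE$.
Pushing down to $B$, we obtain a splitting of $\cE$, a contradiction.

If $Y=X_0$, write $Z_-=B_1\times F_2$. Over $B_1\times\{y\}$, for a general
$y\in F_2$, some component of $\Sigma'$ is a projective subvariety of the total
space of $E_1\subset\OO^{r+1}$ which dominates $B_1$. Its image in $\CC^{r+1}$ is a
single vector. This vector lies in every hyperplane $f_1(b)^\perp$, so it is zero.
Thus $\Sigma$ meets $Z_-$, again a contradiction. The claim is proved.

By Nadel vanishing and Castelnuovo--Mumford regularity, the twist of $J$ by a
fixed line bundle is globally generated \cite[Section 9.4]{Laz04}. So the ideals
$J$ lie in a bounded family, independent of $P$ and $k$. Fix an ample line bundle
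$H$ on $Z_-$. By the claim and the Nullstellensatz, there is a nonzero
$G\in H^0(Z_-,lH)$ such that $\pi^*G$ belongs to $J$ on $Y\setminus Z_+$. By
Noetherian induction on the bounded family, the integer $l$ can be chosen
independently of $J$.

On $X_0$, the invariant valuations whose center meets $Z_-$ satisfy
$u(G)=u'(G)\leq C_lA(u')$, by (A3). Put $\varepsilon_2=c/C_l$. By
Lemma~\ref{lem_chain} and Corollary~\ref{cor_gap}, these valuations satisfy
$u(\bar\Psi)+\varepsilon_2u(G)\leq(1+\eta)A(u)$. The section $\pi^*G$ is constant
along the degeneration. By semicontinuity, every divisorial valuation $u$ of $Y$
whose center is not contained in $Z_+$ satisfies
\[
u(\Psi)+\varepsilon_2u(G)\leq(1+\eta)A(u).
\]
On the other hand, the definition of $J$ gives
\[
(1+\varepsilon_1)u(\Psi)\leq A(u)+u(J)\leq A(u)+u(G).
\]
Eliminating $u(G)$, we find that
\[
c_x(\Psi)\geq\frac{1+\varepsilon_2+\varepsilon_1\varepsilon_2}{1+\varepsilon_2+\eta}
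\qquad\text{for }x\notin Z_+.
\]
It remains to take $\eta=\varepsilon_1\varepsilon_2/2$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We check condition $(*)$ of Proposition~\ref{prop_local}.

On $X$ take $C_+=Z_+$, $C_-=\emptyset$ and $\sigma=+$. If
$v_+(W)\geq k\lambda_0$, use Corollary~\ref{cor_dich}(2). Otherwise use
Corollary~\ref{cor_dich}(1) and Lemma~\ref{lem_free}.

On $X_0$ take $C_\pm=Z_\pm$. If $v_\sigma(W)\geq k\lambda_0$ for some sign
$\sigma$, this sign works by Corollary~\ref{cor_dich}(2). Otherwise
Corollary~\ref{cor_dich}(1) applies to both $Z_+$ and $Z_-$, and by
Lemma~\ref{lem_free} either sign works.
\end{proof}

\section{Gibbs stability}
\label{sec_main}

\subsection{Proof of Theorem A}

Fix $k$ so large that Theorem C holds and $S_k(v_+)<r$. For a divisorial
valuation $w$ of $X^N$, put $a(w)=A(w)-w(\cD_k)$. This is the log discrepancy at
$w$ of the multivalued volume form $\det^{-1/k}$. We must show that $a(w)>0$.

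Let $\tau_i\geq0$ be the value of $w$ on the ideal of $Z_+$, pulled back from the
$i$-th factor. At a general point of the center of $w$, the $i$-th point lies on
$Z_+$ exactly when $\tau_i>0$. If this happens for at most $N/2$ indices, then
$a(w)>0$ by Theorem C.

Otherwise let $\tau$ be the $(\lfloor N/2\rfloor+1)$-th smallest of the $\tau_i$.
Then $\tau>0$, and each of the inequalities $\tau_i>\tau$ and $\tau_i<\tau$ holds
for at most $N/2$ indices.

Let $\cX^{(N)}$ be the $N$-th fiber power over $\CC$ of the test configuration of
Section~\ref{sec_deg}. It is birational to $X^N\times\CC$. Let $\tilde w$ be the
Gauss extension of $w$ with $\tilde w(t)=\tau$. Its center lies in the central
fiber $X_0^N$. The formula $[a:b]\mapsto[ta:b]$ shows that the $i$-th projection
of this center is contained in $Z_+$ if $\tau_i>\tau$, in $Z_-$ if $\tau_i<\tau$,
and in neither if $\tau_i=\tau$. By Theorem C, the pair $(X_0^N,\cD_k)$ is klt at
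a general point of the center.

Choose a basis $(s_j)$ of $H^0(X,-kK_X)$ adapted to $v_+$. The sections
$t^{kr-v_+(s_j)}s_j$ of $-kK_{\cX/\CC}$ restrict to a basis on every fiber. Their
Slater determinant is
\[
\widetilde{\det}=t^{kN(r-S_k(v_+))}\det.
\]
Let $\widetilde\cD$ be its divisor divided by $k$. By inversion of adjunction
\cite[Theorem 5.50]{KM98}, the pair $(\cX^{(N)},X_0^N+\widetilde\cD)$ is log
canonical at a general point of the center of $\tilde w$. Its log discrepancy at
$\tilde w$ is that of the form $\widetilde{\det}^{-1/k}\wedge dt/t$. Since
$\tilde w$ is a Gauss extension, the form $\det^{-1/k}\wedge dt/t$ has log
discrepancy $a(w)$ at $\tilde w$. We conclude that
\[
a(w)\geq\tau N\bigl(r-S_k(v_+)\bigr)>0.
\]
Hence $X$ is Gibbs stable.

The normalized measure $|\det|^{-2/k}$ is then an $\Aut(X)$-invariant probability
measure on $X^N$, absolutely continuous with respect to Lebesgue measure. By
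Poincar\'e recurrence, $\Aut(X)$ contains neither $\CC^*$ nor $\CC$ as an
algebraic subgroup. Being a linear algebraic group, it is finite.

In particular $X$ is not isomorphic to $X_0$. The test configuration $\cX$ has
vanishing Futaki invariant, since $A(v_+)=r=S(v_+)$. So $X$ is K-semistable and
not K-polystable. It admits no K\"ahler-Einstein metric, by \cite{Tia97}. Finally
$\delta(X)=1$, and $1<\gamma_k(X)\leq\delta_k(X)\to1$ by \cite{FO18,BJ20}. \qed

\subsection{Examples}

\begin{exa}
Exchange the roles of $E_1$ and $E_2$. Since $H^1(B_2,E_2)\neq0$, we obtain a
second K-semistable Fano manifold $X^-$ that degenerates to $X_0$. It contains
$Z_-$, and $S_k(v_-)=2r-S_k(v_+)>r$ for large $k$. Therefore
$\gamma_k(X^-)\leq\delta_k(X^-)<1$. The manifolds $X$ and $X^-$ have the same
K-polystable degeneration, yet the canonical point process exists at every large
level on the first and at no large level on the second.
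\end{exa}

\begin{thebibliography}{OSY12}

\bibitem[ABS]{ABS} R. Andreasson, R. J. Berman, L. Svensson, \emph{Gibbs
polystability of Fano manifolds, stability thresholds and symmetry breaking},
arXiv:2511.16173.

\bibitem[Ber18]{Ber18} R. J. Berman, \emph{K\"ahler-Einstein metrics, canonical
random point processes and birational geometry}, Proc. Sympos. Pure Math. 97.1
(2018).

\bibitem[Ber20]{Ber20} R. J. Berman, \emph{An invitation to K\"ahler-Einstein
metrics and random point processes}, Surveys in Differential Geometry 23.

\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and
K-stability}, Adv. Math. 365 (2020).

\bibitem[BLX22]{BLX22} H. Blum, Y. Liu, C. Xu, \emph{Openness of K-semistability
for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem[BX19]{BX19} H. Blum, C. Xu, \emph{Uniqueness of K-polystable
degenerations of Fano varieties}, Ann. of Math. 190 (2019).

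\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DK01]{DK01} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex
singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci.
\'Ec. Norm. Sup\'er. 34 (2001).

\bibitem[Fuj16]{Fuj16} K. Fujita, \emph{On Berman--Gibbs stability and K-stability
of $\mathbb Q$-Fano varieties}, Compos. Math. 152 (2016).

\bibitem[Fuj19]{Fuj19} K. Fujita, \emph{A valuative criterion for uniform
K-stability of $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[Fuj21]{Fuj21} K. Fujita, \emph{K-stability of log Fano hyperplane
arrangements}, J. Algebraic Geom. 30 (2021).

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano
varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

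\bibitem[Han78]{Han78} T. S. Han, \emph{Nonnegative entropy measures of
multivariate symmetric correlations}, Information and Control 36 (1978).

\bibitem[KR14]{KR14} J. Keller, J. Ross, \emph{A note on Chow stability of the
projectivization of Gieseker stable bundles}, J. Geom. Anal. 24 (2014).

\bibitem[Kie93]{Kie93} M. K.-H. Kiessling, \emph{Statistical mechanics of
classical particles with logarithmic interactions}, Comm. Pure Appl. Math. 46
(1993).

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge University Press, 1998.

\bibitem[LW82]{LW82} T. L. Lai, C. Z. Wei, \emph{Least squares estimates in
stochastic regression models with applications to identification and control of
dynamic systems}, Ann. Statist. 10 (1982).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry II},
Springer, 2004.

\bibitem[Li17]{Li17} C. Li, \emph{K-semistability is equivariant volume
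minimization}, Duke Math. J. 166 (2017).

\bibitem[LWX21]{LWX21} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric
tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for
valuations computing stability thresholds and applications to K-stability}, Ann.
of Math. 196 (2022).

\bibitem[LZ22]{LZ22} Y. Liu, Z. Zhu, \emph{Equivariant K-stability under finite
group action}, Internat. J. Math. 33 (2022).

\bibitem[MS82]{MS82} J. Messer, H. Spohn, \emph{Statistical mechanics of the
isothermal Lane--Emden equation}, J. Statist. Phys. 29 (1982).

\bibitem[OSY12]{OSY12} H. Ono, Y. Sano, N. Yotsutani, \emph{An example of an
asymptotically Chow unstable manifold with constant scalar curvature}, Ann. Inst.
Fourier 62 (2012).

\bibitem[ST19]{ST19} S. Saito, R. Takahashi, \emph{Stability of anti-canonically
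balanced metrics}, Asian J. Math. 23 (2019).

\bibitem[Tia87]{Tia87} G. Tian, \emph{On K\"ahler-Einstein metrics on certain
K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. 89 (1987).

\bibitem[Tia97]{Tia97} G. Tian, \emph{K\"ahler-Einstein metrics with positive
scalar curvature}, Invent. Math. 130 (1997).

\bibitem[XZ20]{XZ20} C. Xu, Z. Zhuang, \emph{On positivity of the CM line bundle
on K-moduli spaces}, Ann. of Math. 192 (2020).

\bibitem[XZ26]{XZ26} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano
varieties}, arXiv:2601.15576.

\end{thebibliography}

\end{document}
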